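\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theoreme}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemme}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remarque}[proposition]{Remark}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Spectral gap and smoothing effect]{Spectral gap and smoothing effect\\ outside convex obstacles in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet Laplacian outside finitely many smooth strictly convex obstacles in $\R^3$, none of which meets the convex hull of two others, has a resonance free strip. Nothing is assumed about the topological pressure or the expansion rates of the billiard flow. It follows that the Schr\"odinger equation has the $H^{1/2}$ smoothing effect up to a logarithm, and that the local energy of waves decays exponentially, with an arbitrarily small loss of derivatives.\\
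{\sc R\'esum\'e.} On \'etablit, sans condition de pression, l'existence d'une bande sans r\'esonances \`a l'ext\'erieur d'obstacles strictement convexes de $\R^3$ v\'erifiant la condition de non \'eclipse. On en d\'eduit l'effet r\'egularisant avec perte logarithmique et la d\'ecroissance exponentielle de l'\'energie locale.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^d$ be the exterior of a smooth compact obstacle, and let $u=e^{it\Delta_D}u_0$ solve
\begin{equation}
(i\partial_t+\Delta)u=0\ \text{ in }\R\times\Omega,\qquad u|_{\partial\Omega}=0,\qquad u|_{t=0}=u_0\in L^2(\Omega).
\end{equation}
When no ray of geometric optics is trapped, $u$ gains half a derivative locally (Burq--G\'erard--Tzvetkov~\cite{BGT}): for $\chi\in C_0^\infty(\R^d)$,
\begin{equation}\label{smooth}
\|\chi u\|_{L^2(\R;H^{1/2}(\Omega))}\le C\|u_0\|_{L^2}.
\end{equation}
Burq~\cite{Bu} showed that a trapped ray destroys \eqref{smooth}. He also showed that only a logarithm is lost outside a union of disjoint strictly convex bodies $\Theta_1,\dots,\Theta_N$ satisfying two hypotheses of Ikawa~\cite{Ik}. The first is the no eclipse condition
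\begin{equation}\label{eclipse}
\operatorname{conv}(\Theta_i\cup\Theta_j)\cap\Theta_k=\emptyset\qquad\text{for distinct } i,j,k.
\end{equation}
The second asks the bodies to be strongly curved and far apart. In dynamical terms it is a pressure condition $P(1/2)<0$ (Gaspard--Rice~\cite{GR}, Nonnenmacher--Zworski~\cite{NZ}), which says that the reflected waves would decay even if they were all in phase. Petkov--Stoyanov~\cite{PS} went slightly beyond this threshold, under further assumptions when $d\ge3$.

Zworski~\cite[Conjecture 3]{Zw} conjectured that hyperbolic trapping gives a resonance free strip with no such condition. Using the fractal uncertainty principle introduced by Dyatlov--Zahl~\cite{DZa}, this was proved by Bourgain--Dyatlov~\cite{BD} for convex cocompact hyperbolic surfaces. Vacossin~\cite{Va1,Va2}, building on Dyatlov--Jin--Nonnenmacher~\cite{DJN}, proved it for obstacles in the plane. In higher dimension there are results for classes of real and complex hyperbolic manifolds (Cohen~\cite{Co}, Cunningham~\cite{Cu}) and for baker's maps with two constant expansion rates (Jin--Zhang--Zhang~\cite{JZZ}). As is pointed out in~\cite{JZZ}, the known uncertainty principles do not apply directly to obstacles in $\R^3$, the case studied by Ikawa. We settle this case.

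\begin{theoreme}\label{th1}
Let $\Theta_1,\dots,\Theta_N\subset\R^3$, $N\ge2$, be disjoint compact convex bodies with $C^\infty$ boundaries of positive curvature, satisfying \eqref{eclipse}. Let $\Omega$ be the complement of their union. There exist $\alpha,p>0$ such that for every $\chi\in C_0^\infty(\R^3)$ the operator $R_\chi(\tau)=\chi(-\Delta_D-\tau^2)^{-1}\chi$ extends holomorphically from $\im\tau>0$ to $\im\tau>-\alpha$, and
\begin{align}
\|R_\chi(\tau)\|_{L^2\to L^2}&\le C(1+|\tau|)^p,&& |\im\tau|<\alpha,\label{poly}\\
\|R_\chi(\tau)\|_{L^2\to L^2}&\le C\,\frac{\log(2+|\tau|)}{1+|\tau|},&&\tau\in\R.\label{log}
\end{align}
\end{theoreme}

\begin{theoreme}\label{th2}
Under the same assumptions, let $H_D^{1/2,-}$ be the domain of $(1-\Delta_D)^{1/4}\log^{-1/2}(2-\Delta_D)$. Then
\begin{equation}
\|\chi e^{it\Delta_D}u_0\|_{L^2(\R;H_D^{1/2,-})}\le C\|u_0\|_{L^2(\Omega)}.
\end{equation}
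In particular \eqref{smooth} holds with $H^{1/2-\e}$ in place of $H^{1/2}$, for every $\e>0$.
\end{theoreme}

\begin{remarque}
Some loss is necessary by \cite[Theorem 1]{Bu}. For operators without boundary, the logarithm in \eqref{log} is known to be the least loss that trapping can cause~\cite{BBR}.
\end{remarque}

Both results come from an estimate for open quantum maps.

\begin{theoreme}\label{th3}
Let $\Sigma$ be a compact surface and $F$ a smooth canonical transformation between open subsets of $T^*\Sigma$. Let $K$ be a compact, locally maximal, totally disconnected hyperbolic set of $F$. There exist $C_0,\beta>0$ with the following property. Let $M$ be a semiclassical Fourier integral operator of order $0$ associated with $F$, microlocalized in an isolating neighbourhood of $K$, with $\|M\|\le1$. Then for small $h$
\begin{equation}
\|M^n\|_{L^2(\Sigma)\to L^2(\Sigma)}\le h^\beta\qquad\text{if } n\ge C_0\log(1/h).
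\end{equation}
\end{theoreme}

\begin{remarque}
When $\Sigma$ is a curve this is Vacossin's estimate~\cite{Va1}. Here there are two unstable directions, and we assume no pinching and no dominated splitting. The proof uses repeatedly that there are exactly two, and it does not cover obstacles in dimension $d\ge4$. It gives no explicit value for $\alpha$.
\end{remarque}

Let us describe the proof of Theorem~\ref{th3}. Near a trapped point, the waves which stay trapped in the future have their positions near a Cantor set $X\subset\R^2$. Those which were trapped in the past have their frequencies near a Cantor set $Y\subset\R^2$. At a given scale $X$ and $Y$ may look like families of parallel lines, and if the two families are orthogonal there is no uncertainty principle. We show that this is the only obstruction, although $X$ and $Y$ need not be uniformly porous. We then show that no orbit meets this obstruction at all times and at all the scales which can be used. Few scales can be used, because the stable and unstable laminations are only H\"older continuous. However, an orbit which keeps the two families orthogonal must contain long pieces where the expansion is nearly conformal, and such pieces make further scales available.

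Section~\ref{s2} studies the sets $X$ and $Y$, and Section~\ref{s3} proves the uncertainty principle. In Section~\ref{s4} we find a good time and scale on each orbit. Theorem~\ref{th3} is proved in Section~\ref{s5}. Section~\ref{s6} contains the proofs of Theorems~\ref{th1} and~\ref{th2} and ends with the application to the wave equation.

\section{Geometry of the trapped set}\label{s2}
We put $T=\log(1/h)$. Statements hold for $h$ small enough, and constants are uniform on $K$. For parameters, $a\ll b$ means that $a$ is small enough in terms of $b$. We extract subsequences without mention; limits of sets are taken in the local Hausdorff sense.

We write $B(x,r)$ and $B(r)$ for discs in $\R^2$, $\D$ for the unit disc of $\C$, and $\B$ for the unit ball of $\C^2$. An \emph{ellipse} is a set $G=g(B(1))$ with $g\in GL_2(\R)$. Its area is $|G|$, its complexification is $G^\C=g(\B)$, and its dual is $G^*={}^tg^{-1}(B(1))$. In \emph{$G$-coordinates}, $G$ is the unit disc.

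\subsection{Cells}
We use the standard theory of hyperbolic sets~\cite{KH}. The set $K$ has local product structure. The local manifolds $W^u(\rho)$, $W^s(\rho)$ are uniformly smooth Lagrangian surfaces, and their tangent planes are H\"older continuous, with some exponent $\vartheta>0$. At each $\rho\in K$ we choose uniformly smooth symplectic coordinates $(x,\xi)$ such that $W^u(\rho)=\{\xi=0\}$, $W^s(\rho)=\{x=0\}$, and $|dx|$ induces an adapted H\"older metric on $E^u$. Then
\begin{equation}
dF^k(\rho)=\operatorname{diag}(A_k,{}^tA_k^{-1}),\quad k\in\mathbb Z,\qquad \|A_1^{-1}\|\le\theta<1.
\end{equation}
Let $X=X_\rho$ be the set of small $x$ with $(x,0)\in K$, and $Y=Y_\rho$ the set of small $\xi$ with $(0,\xi)\in K$. Everything said about $X$ applies to $Y$, with $F^{-1}$ in place of $F$.

\begin{lemme}\label{cells}
There are an integer $n_0$ and, for $x\in X$ and $t\in\mathbb N$, injective holomorphic maps $\Phi_t=\Phi_{x,t}:\B\to\C^2$, real on real points, with inverses $\Psi_t$, such that:
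\begin{enumerate}
\item $\Phi_0$ is a fixed dilation, $|\Psi_t(x)|\le1/100$, and $\Phi_{t+1}=\Phi_t\circ\varphi_t$. Here $\varphi_t$ is holomorphic on $2\B$, maps $\B$ into $\B/100$, and satisfies
$c|Z-Z'|\le|\varphi_t(Z)-\varphi_t(Z')|\le|Z-Z'|/100$.
\item On real points, $\Psi_t$ is $F^{n_0t}|_{W^u(\rho)}$ followed by a uniformly bi-Lipschitz $C^1$ chart.
\item If $\Phi_{x,t}(\B)$ and $\Phi_{x',t}(\B)$ have a real point in common, then $\Phi_{x,s}=\Phi_{x',s}$ for $s\le t-C_1+1$.
\end{enumerate}
\end{lemme}

The proof is a variant of Sternberg's argument~\cite{St}. Cut $K$ into small open and closed pieces, which define itineraries. Call $x,x'$ $t$-equivalent if their itineraries agree up to time $n_0t+l$, and choose a representative in each class. We take $X$ so small that it is a single $0$-class, represented by $0$. Parametrize the unstable manifold at the $n_0t$-th iterate of the representative by $Z\mapsto(\e_0Z,0)$. Take $n_0$ large, $\e_0$ small and then $l$ large. In these charts $F^{-n_0}$ is a map $f_t$ on $B(4)$ with
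\[
|f_t(0)|,\ \|df_t\|\le10^{-3},\qquad\|df_t^{-1}\|\le C,\qquad D^kf_t=O_k(\e_0)\quad(k\ge2).
\]
Let $H_0=\mathrm{Id}$, let $\varphi_t$ be the Taylor polynomial of order $p$ of $H_t\circ f_t$ at $0$, and let $H_{t+1}=\varphi_t^{-1}\circ H_t\circ f_t$. Each $H_t$ is tangent to the identity to order $p$. Suppose that $\|D^{p+1}H_t\|\le\e_1$ on $B(4)$. Then $\varphi_t$ is within $O_p(\e_1)$ of an affine map, and the chain rule gives
\[
\|D^{p+1}H_{t+1}\|\le(2C+C_p\e_1)(10^{-3p}\e_1+C_p\e_0)\le\e_1
\]
if $p$ is large and $\e_0\ll\e_1\ll1$. This proves (1) and (2), because $\varphi_0\cdots\varphi_{t-1}H_t=f_0\cdots f_{t-1}$. In (3) the two orbits stay $C\e_0$-close up to time $n_0t$, so their itineraries agree up to that time. \qed

\medskip
The \emph{cell of depth $t$} of $x$ is $U_t=U_t(x)=\Phi_t(\B/2)$. Its diameter is at most $100^{-t}$, so only depths $t\le T$ will matter. Put
\[
S_t=\{v\in\R^2:\ x+\D v\subset U_t\},
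\]
and let $E_t$ be an ellipse of largest area such that $x+E_t^\C\subset U_t$. By (1), the points where $|\Psi_t-\Psi_t(x)|\le c^k$ belong to $U_{t+k}$. Hence the Schwarz lemma gives, for any balanced $V\subset\C^2$,
\begin{equation}\label{schwarz}
x+V\subset U_t\ \Longrightarrow\ x+V/4\subset\Phi_t(\B/4)\ \text{ and }\ x+cV\subset U_{t+1}.
\end{equation}
By (2), a limit of sets $\Psi_t(X\cap U_t)$ is a bi-Lipschitz image of a subset of $K$. Therefore
\begin{equation}\label{td}
\text{every limit of sets $\Psi_t(X\cap U_t)$ is totally disconnected.}
\end{equation}

Let $V_t$ be the balanced convex hull of $\Phi_t(\B)-x$. We call $t$ \emph{$D$-regular} if $\operatorname{vol}V_t\le D\operatorname{vol}V_{t+1}$. In that case $V_t\subset CDV_{t+1}$. The volumes decrease and are at least $c^{t+1}$, so
\begin{equation}\label{reg}
\#\{t\le T:\ t\text{ is not $D$-regular}\}\le CT/\log D.
\end{equation}

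\subsection{Lines in regular cells}
\begin{lemme}\label{curves}
Consider a sequence of cells of $D$-regular depth, each written in some real affine coordinates centred at its point $x$. Assume that $\sup|\Phi_t|\to\infty$.
\begin{enumerate}
\item Let $z_n\in\overline{U_t}$ converge to $z$. There are holomorphic curves through $z_n$, on which the oscillation of $\Psi_t$ tends to $0$, converging locally uniformly to a nonconstant polynomial curve $\gamma:\C\to\C^2$ through $z$.
\item Suppose that $\Phi_t(\B/4)$ contains holomorphic curves converging to a polynomial parametrization of a complex line $\ell$, and holomorphic discs converging to an affine disc $\Delta$ not parallel to $\ell$. Then $U_t$ eventually contains any compact subset of the union of the parallels to $\ell$ through $\Delta$.
\end{enumerate}
\end{lemme}

For (1) we rescale as in Zalcman's lemma~\cite{Za}. Put $Z_n=\Psi_t(z_n)$ and $m(r)=\sup_{Z_n+r\B}|\Phi_t-z_n|$. By regularity, $\Phi_t/\sup|\Phi_t|$ has a nonzero limit. It vanishes at $\lim\Psi_t(x)$, so it is not constant. Thus $m(1/4)\to\infty$ and $m(1/2)\le Cm(1/4)$. The three circles theorem gives $m(Rr)\le R^Cm(r)$ for $R\ge1$, $Rr\le1/4$. Define $r_n$ by $m(r_n)=1$. Then $r_n\to0$, and $\Phi_t(Z_n+r_n\,\cdot)$ converges to a nonconstant polynomial map. We restrict it to a line through $0$.

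For (2), let $z$ be a limit of points of $\partial U_t$ and take $\gamma$ from (1). On the curves approximating $\gamma$ we have $|\Psi_t|\to1/2$, so they avoid $\Phi_t(\B/4)$. Isolated intersections of holomorphic curves in $\C^2$ persist under perturbation. Hence $\gamma$ has no isolated intersection with $\ell$ or with $\Delta$. Since $\gamma$ is polynomial, the first fact forces it to parametrize a parallel to $\ell$. By the second, this parallel misses $\Delta$. So $\partial U_t$ eventually avoids each compact subset of the cylinder over $\Delta$, and (2) follows by connectedness. \qed

\medskip
As a first consequence,
\begin{equation}\label{convex}
S_t\subset C_DE_t\qquad\text{if $t$ is $D$-regular.}
\end{equation}
Indeed, there is $c_D>0$ such that $x+c_D(\D v_1+\D v_2)\subset U_t$ for all independent $v_1,v_2\in S_t$. If this failed for $c_D=1/n$, we would contradict (2) and \eqref{schwarz} in the coordinates where $v_1=(n,0)$, $v_2=(0,1)$. Choosing $|v_1\wedge v_2|$ maximal gives \eqref{convex}.

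\begin{definition}
Let $G$ be an ellipse and $D$ an integer. The triple $(x,t,G)$ is \emph{$D$-tame} if $t$ is $D$-regular and
\[
x+G^\C\subset U_t,\qquad S_t\subset DG,\qquad x+(1-1/D)G^\C\not\subset U_{t+D}.
\]
\end{definition}

\begin{lemme}\label{tame}
Along a sequence of $D$-tame triples, let $\Psi$ be a limit of $\Psi_t$ on $\B$, in $G$-coordinates centred at $x$. Then $\Psi$ is constant on no segment of $B(1/10)$. Consequently there is $n=n(D)$ such that $S_{t+n}\subset S_t/2$ for every $D$-tame triple.
\end{lemme}

The last condition in the definition shows that $\Psi$ is not constant. If $\Phi_t$ stays bounded, its limit is a left inverse of $\Psi$ and we are done. Otherwise suppose that $\Psi$ is constant on a segment, and hence on $\ell\cap\B$, where $\ell$ is the complexified line. Near a generic point of the segment, the fibre of $\Psi$ coincides with $\ell$. The curve given by Lemma~\ref{curves}(1) at this point therefore parametrizes $\ell$. Since $|\Psi|<1/4$ on $\B/10$, Lemma~\ref{curves}(2) applies with a small disc $\Delta$ through $0$. This contradicts $S_t\subset DG$. Finally, $\Psi_t(U_{t+n})$ has diameter at most $100^{-n}$. By compactness and the first part, $S_{t+n}\subset G/20$ for large $n$. \qed

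\begin{proposition}\label{power}
Fix $\e,\delta>0$ and let $t<t'\le T$.
\begin{enumerate}
\item Every real segment centred at $x$ and contained in $U_t$ lies in $x+h^{-\e}E_t$.
\item If $x+G^\C$ lies in $U_t$ but not in $U_{t+1}$, and $\e'\ll\e$, then the oscillation of $\Psi_t$ on $x+h^{\e'}G$ is at least $h^\e$.
\item If $|E_{t'}|\le h^\delta|E_t|$, then $[t,t']$ contains $c(\delta)T$ disjoint intervals $[s,s']$ such that $S_{s'}\subset S_s/2$.
\end{enumerate}
\end{proposition}

We first observe that for fixed $\sigma,N>0$ and $s\le\max(t-\sigma T,0)$,
\begin{equation}\label{polyn}
\text{on $U_t$, the map $\Psi_s$ is within $h^N$ of a polynomial of degree at most $d(\sigma,N)$.}
\end{equation}
To see this, split $\Psi_s$ into a bounded number of blocks of at most $\sigma'T$ maps $\varphi_j^{-1}$, with $\sigma'\ll\sigma$. The block starting at depth $j$ is holomorphic and bounded on the ball of radius $h^{\sigma/2}$ about $\Psi_j(x)$, while $\Psi_j(U_t)$ has diameter at most $h^\sigma$. We replace each block by a Taylor polynomial of high degree. The errors are amplified by at most $h^{-C}$.

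In (2), the oscillation of $\Psi_s$ on $x+G^\C$ is at least $h^{C\sigma}$ for the largest such $s$. By \eqref{polyn}, its oscillation on the real ellipse $x+h^{\e'}G$ is at least $ch^{C\sigma+d\e'}$. That of $\Psi_t$ is larger, which proves (2).

For (1) we may assume $t\ge3\sigma T$, where $\sigma\ll\e$. By \eqref{reg} there is a $D(\sigma)$-regular depth in $[t-\sigma T,t]$. So \eqref{convex} and \eqref{schwarz} give $S_t\subset h^{-C\sigma}E_t$. Now let $x+[-1,1]v\subset U_t$ and $t_1=t-\lceil\sigma T\rceil$. Take the largest $a\le1$ with $av\in S_{t_1}$. Apply \eqref{polyn} on $U_{t_1}$, with $\sigma'\ll\sigma$ in place of $\sigma$, and compare the disc $x+\D av$ with its real diameter. The oscillation of $\Psi_{t_1}$ on this disc is $O(h^{\sigma-C\sigma'})$. Hence $a=1$, and $h^{C\sigma}v\in S_t$ by \eqref{schwarz}.

In (3), the ratios $|E_s|/|E_{s+1}|$ lie in $[1,C]$. So at least $c\delta T$ of them exceed $e^{\delta/2}$. By \eqref{reg} and \eqref{convex}, the triple $(x,s,E_s)$ is $D(\delta)$-tame for half of these $s$. We conclude by Lemma~\ref{tame}. \qed

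\subsection{Flat points}
The scales $r$ below lie between $h$ and $h^{1/10}$. Directions are real unit vectors up to sign.

\begin{definition}
A point $x\in X$ is \emph{$\delta$-flat at scale $r$ in the direction $v$} if some cell $U_t(x)$ contains the segment $x+[-1,1]h^{-\delta}rv$ but not the disc $B(x,r)$.
\end{definition}

\begin{proposition}\label{flat}
Suppose that $x$ is $\delta$-flat at scale $r$ in the direction $v$.
\begin{enumerate}
\item Any other such direction is within $h^{\delta/2}$ of $v$.
\item If $\delta'\ll\delta$, every $x'\in X\cap B(x,h^{-\delta'}r)$ is $\delta/2$-flat in the direction $v$ at every scale $r'\in[h^{\delta'}r,h^{-\delta'}r]$.
\item Let $B(r)\subset G\subset B(h^{-\delta/2}r)$ and $x+G^\C\subset U_t$. In $G$-coordinates centred at $x$ with second axis $v$, the cell $U_t$ contains $\frac13\D\times R\D$ for any fixed $R$.
\end{enumerate}
\end{proposition}

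We use Proposition~\ref{power}(1) with an arbitrarily small $\e$. At the first depth $t$ where $B(x,r)\not\subset U_t$, both segments lie in $x+h^{-\e}E_t$. The minor semi-axis of $E_t$ is less than $r$, which gives (1).

For (2), put $r_0=h^{-2\delta'}r$ and let $t_0$ be the last depth with $B(x,r_0)\subset U_{t_0}$. The ellipse $E_{t_0}(x)$ contains $h^\e$ times this disc and $h^\e$ times the segment. In particular $x'\in x+E_{t_0}(x)/2$, so $x$ and $x'$ have the same cell at depth $t_1=t_0-C_1$. From now on we work at $x'$. We have $E_{t_1}\supset h^{2\e}E_{t_0}(x)$, and the minor semi-axis of $E_{t_1}$ is $O(r_0)$ by \eqref{schwarz}. Let $t'$ be the first depth with $B(x',r')\not\subset U_{t'}$. Then $S_{t'}\supset B(h^{2\e}r')$, so $S_{t'}\not\subset h^{4\delta'}S_{t_1}$. By Proposition~\ref{power}(3), $|E_{t'}|\ge h^{\delta/4}|E_{t_1}|$. Since $E_{t'}\subset h^{-\e}E_{t_1}$, we get $E_{t'}\supset h^{\delta/4+\e}E_{t_1}$. This ellipse contains the required segment.

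In (3), the cell $U_t$ contains $B(x,r)$, so it also contains the long segment. Hence it contains $\B\cup(h^{2\e}\D\times h^{-\delta/3}\D)$ in $G$-coordinates. Being a domain of holomorphy, it contains the logarithmically convex hull of this Reinhardt domain. For $\e\ll\delta,1/R$, the hull contains $\frac13\D\times R\D$. \qed

\section{An uncertainty principle}\label{s3}
The \emph{spectrum} of $f$ is the support of its ordinary Fourier transform. We consider the estimate
\begin{equation}\label{fup}
\|f\|_{L^2(X'+B(h^\lambda r))}\le h^\beta\|f\|_{L^2(\R^2)}.
\end{equation}

\begin{proposition}\label{FUP}
In each of the two cases below, \eqref{fup} holds with some $\beta>0$ independent of $\rho$, $r$ and $h$.
\begin{enumerate}
\item Let $0<\lambda<1/100$, $\delta\ll\lambda$ and $h^{1/2}\le r\le h^{1/5}$. The point $0\in X$ is not $\delta$-flat at scale $r$ in any direction, $X'=X\cap B(h^{-2\delta}r)$, $Y'=Y$, and $f$ has spectrum in $h^{-1}Y'+B(h^{-\delta}/r)$.
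\item Let $\lambda\ll\delta$ and $r=h^{1/2}$. The points $0\in X$ and $0\in Y$ are $\delta$-flat at scale $r$ in directions $v,w$ with $|v\cdot w|\ge h^{\lambda/10}$. The sets $X',Y'$ are the parts of $X,Y$ in $B(h^{-20\lambda}r)$, and $f$ has spectrum in $h^{-1}Y'+B(h^{-\lambda/20}/r)$.
\end{enumerate}
\end{proposition}

As in~\cite{BD}, the gain comes from unique continuation at many scales. We argue by contradiction. From a counterexample we shall extract a tempered distribution which violates the following lemma.

\subsection{A uniqueness lemma}
A \emph{cap} of a closed set $S\subset\R^2$, in the direction $\omega_0$, is a compact and relatively open subset of $S\cap\{z\cdot\omega_0\ge c\}$ which is not contained in the line $z\cdot\omega_0=c$. The next lemma combines the ideas of Beurling's gap theorem~\cite[Chapter VII]{Ko} and of Holmgren's theorem~\cite[Chapter VIII]{Ho}.

\begin{lemme}\label{cap}
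Let $u\in\mathcal S'(\R^2)$. If $\supp u$ has a cap in the direction $\omega_0$, then $\dist(R\omega,\supp\hat u)=o(R)$ as $R\to+\infty$, for every unit vector $\omega$ near $\omega_0$.
\end{lemme}

After raising $c$ slightly we have a cap in the direction $\omega$. After a translation, $c=0$. Take Ehrenpreis cutoffs $\chi_N$, equal to $1$ on a fixed neighbourhood of the cap and supported in a slightly larger one, with $|\partial^\alpha\chi_N|\le(CN)^{|\alpha|}$ for $|\alpha|\le N$. For a polynomial $p$, put
\[
F_N(\zeta)=\langle u,\chi_N\,p\,e^{-i\zeta z\cdot\omega}\rangle .
\]
We have $z\cdot\omega<0$ on $\supp u\cap\supp(\chi_N-\chi_1)$. So $|F_N-F_1|\le C(N+|\zeta|)^C$ for $\im\zeta\ge0$.

Suppose that $\hat u$ vanishes on $B(R\omega,2\nu R)$ for a sequence $R\to\infty$. For $|\zeta-R|\le\nu'R$ and $\nu'\ll\nu$, Parseval's formula and integration by parts give
\[
|F_N(\zeta)|\le R^Ce^{C\nu'R}(CN/\nu R)^{N-C}.
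\]
This is bounded when $N$ is a suitable small multiple of $\nu R$. So $F_1$ is polynomially bounded on the upper halves of these discs.

Now $F_1$ is the Fourier transform of the image of $\chi_1pu$ under $z\mapsto z\cdot\omega$. If this image is nonzero and $s$ is the maximum of its support, then $R^{-1}\log|F_1(R\zeta)|\to s\im\zeta$ in $L^1_{\rm loc}(\im\zeta>0)$, see \cite[Sections 16.1, 16.3]{Ho}. Hence $s\le0$. As $p$ is arbitrary, $\chi_1u=0$ in $\{z\cdot\omega>0\}$, which is a contradiction. \qed

\subsection{Good frequencies}
For an ellipse $H$, let $d(\xi,H)$ be the largest $t\le T$ such that $h(\xi+H^\C)\subset U_t(y)$ for some $y\in Y$, or $0$ if there is none. Given a large constant $\Lambda$, put
\[
d^\flat(\xi,H)=\min_{i\in\mathbb N}\big(d(\xi,2^iH)+\Lambda i\big)\in[0,T].
\]
We call $\xi$ \emph{good} for $H$ if the minimum is attained at $i=0$, and \emph{bad} otherwise. Since $d$ decreases when the complex ellipsoid grows,
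\begin{equation}\label{drop}
4H\subset H',\quad \xi-\xi'\in H'/2\quad\Longrightarrow\quad d^\flat(\xi',H')\le d^\flat(\xi,H)-\Lambda\mathbf 1_{\xi\text{ bad}}.
\end{equation}

\begin{lemme}\label{holes}
Let $h\to0$ and $B(h^\lambda r)\subset G\subset B(r)$. Let $\xi\in h^{-1}Y'+G^*$ be good for $G^*$, and let $Y_\infty$ be a limit of $h^{-1}Y'$ in $G^*$-coordinates centred at $\xi$. Then $\limsup_{R\to\infty}\dist(R\omega,Y_\infty)/R>0$ for a dense set of unit vectors $\omega$. In case (2), if $w$ is the second axis, the same holds for $Y_\infty+\{0\}\times\R$.
\end{lemme}

Put $d_i=d(\xi,2^iG^*)$, so that $d_0-d_i\le\Lambda i$. After extraction, there are infinitely many $i$ such that $d_i-d_{i+1}\le\Lambda+1$ eventually. Fix such an $i$, and $y\in Y'\cap h(\xi+G^*)$. By Lemma~\ref{cells}(3), the ball $2^{i+1}\B$ lies in the cell of $y$ of depth $t=d_{i+1}-C_1$. The oscillation of $\Psi_t$ on $2^i\B$ is at least $c(\Lambda)$, since otherwise $d_i$ would be too large. Let $h\to0$ and then $i\to\infty$. The maps $\Psi_t(2^i\,\cdot)$ converge to a nonconstant holomorphic map on $2\B$. By \eqref{td}, the limit of $2^{-i}Y_\infty$ has empty interior near $0$. This proves the first assertion.

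In case (2), Proposition~\ref{flat}(2),(3) shows that the limit of $\Psi_t$ is defined and bounded on $2^{i-1}\D\times\C$ for $i\ge3$. It is therefore a function of the first variable. The same argument then applies to the projection of $Y_\infty$ on the first axis. \qed

\subsection{Following the cells}
Fix $\chi\in\mathcal S(\R^2)$ with $\|\chi\|_{L^2}=1$ and spectrum in $B(1/4)$. For $G=g(B(1))$ put $\chi_G=|\det g|^{-1/2}\chi\circ g^{-1}$.

We observe a point $x$ with increasing precision. Given an ellipse $G_j$, we draw $y_j$ with density $|\chi_{G_j}(x-y_j)|^2$. We then choose $G_{j+1}$ by a measurable rule which depends on $(y_j,G_j)$ but not on $x$. In $G_j$-coordinates, $G_{j+1}$ has semi-axes $1/4$ and $1/(4Q)$, where $Q$ is a constant. We stop at $J=\lfloor\lambda T/(2\log4Q)\rfloor$.

In case (1) we start from $G_0=B(h^{2\delta}r)$. In case (2) we take $Q=1$ and let $g_0$ be the matrix with columns $\frac12h^{\lambda/10}r\,w^\perp$ and $\frac12h^{\lambda/10}r\,v$. Then $v$ and $w$ are the second axes of the $G_j$- and $G_j^*$-coordinates. In both cases $G_J\supset B(h^{3\lambda/4}r)$.

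For $\bar x\in X$ let $t(\bar x,G)$ be the last depth with $\bar x+G^\C\subset U_t(\bar x)$, and put $t_j=t(\bar x,G_j)$. We call $\bar x$ \emph{favourable} for $G_j$ if $(\bar x,t_j,G_j)$ is $D$-tame in case (1), and if $t_{j+1}<t_j+D$ in case (2).

\begin{lemme}\label{track}
There are a rule and constants $D,c_0>0$ with the following property. If $\bar x\in X'$ and $|x-\bar x|\le h^\lambda r$, the expected number of $j<J$ for which $\bar x$ is favourable is at least $c_0J$.
\end{lemme}

In case (2) this is clear, because $t_j$ is nondecreasing and at most $T$.

In case (1) the rule is to stretch the ellipse along the cells. It involves constants $Q,n_*,D_0,R_*$, chosen in this order. Say that $x'\in X$ is regular for $G$ if $t(x',G)-C_1$ is $D_0$-regular. Call \emph{long} a vector of $S_{t(x',G)}(x')$ whose $G$-norm is at least $R_*$. We claim that for $R_*$ large, if $x',x''$ are regular for $G$ and $x'-x''\in2n_*G$, then any two long vectors at these points span lines making an angle at most $1/(4Q)$ in $G$-coordinates.

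If not, let $R_*\to\infty$. The two real segments cross. If $t=t(x',G)\le t(x'',G)$, Lemma~\ref{cells}(3) puts both complex discs in $\Phi_{x',t-C_1}(\B/4)$. By Lemma~\ref{curves}(2), $U_{t-C_1}(x')$ contains arbitrarily large balls. By \eqref{schwarz} this contradicts the definition of $t$.

The rule is now the following. If some regular point of $y_j+n_*G_j$ has a long vector, we take the major axis of $G_{j+1}$ within $1/(4Q)$ of its direction, in a fixed finite set of directions. Otherwise we make a fixed choice.

We now work at $\bar x$. Let $R_j\ge1$ be the largest $G_j$-norm of a vector of $S_{t_j}$. Let $k_j\ge0$ be the largest integer with $S_{t_{j+1}}\subset2^{-k_j}S_{t_j}$. Call step $j$ ordinary if $\bar x$ is regular for $G_j$ and lies in $y_j+n_*G_j$. Then
\begin{equation}\label{drift}
\begin{aligned}
R_{j+1}&\le4Q\,2^{-k_j}R_j&&\text{always},\\
R_{j+1}&\le\max(6\cdot2^{-k_j}R_j,\,4QR_*)&&\text{at an ordinary step.}
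\end{aligned}
\end{equation}
By \eqref{schwarz}, $t_j$ takes each value a bounded number of times. By \eqref{reg} we can choose $n_*$ and $D_0$ so that, with probability at least $1/2$, at most $J/\log4Q$ steps are not ordinary. We work on this event.

We have $R_0\le h^{-\delta_1}$, where $\delta_1$ is as small as we wish if $\delta$ is small. Otherwise $\bar x$ would be $\delta_1/2$-flat at scale $h^\delta r$, and Proposition~\ref{flat}(2) would contradict the hypothesis. So \eqref{drift} gives $\log R_J\le\delta_1T+CJ+O(1)\le\lambda T/10$ for $Q$ large. By \eqref{schwarz}, $|E_{t_J}|\le CR_J|G_J|$, whence $|E_{t_J}|\le h^{\lambda/4}|E_{t_0}|$. Proposition~\ref{power}(3) yields $\sum k_j\ge c_1T-J$, where $c_1$ depends only on $\lambda$. If $N_1$ is the number of $j$ with $R_j\le4QR_*$, then \eqref{drift} gives
\[
0\le\log R_J\le\delta_1T+CJ+N_1\log4Q-c_1T\log2 .
\]
For $Q$ large and $\delta_1$ small, we get $N_1\ge cJ$. Among these steps, all but $CT/\log D$ have $t_j$ $D$-regular and $t_{j+1}<t_j+D$. Such steps are favourable when $D\ge4QR_*$. \qed

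\subsection{Proof of Proposition~\ref{FUP}}
Put $X^\sharp=X'+B(h^\lambda r)$. If the proposition is false, there are sequences $h\to0$, $\e\to0$ and $f$ with $\|f\|=1$ and $p=\|f\|_{L^2(X^\sharp)}^2\ge h^\e$. We select a scale by an entropy increment, in the spirit of~\cite{Ta}.

For $a=(y_0,\dots,y_j)$ write $G_a=G_j$ and
\[
f_a=f\prod_{i\le j}\chi_{G_i}(\cdot-y_i),\qquad P_a=\frac1p\|f_a\|_{L^2(X^\sharp)}^2,\qquad Z_a=\big\|e^{\e d^\flat(D_x,G_a^*)/2}f_a\big\|^2 .
\]
The spectrum of $f_a$ lies in $h^{-1}Y'+G_a^*$. The function $P_a$ is the density of the observations $a_j=(y_0,\dots,y_j)$ when $x$ is drawn with density $\mathbf 1_{X^\sharp}|f|^2/p$. Let $\mu_a$ be the conditional law of $x$ given $a$.

Let $f_{a,s}$ be the part of $f_a$ with frequencies in $\{e^{\e d^\flat(\cdot,G_a^*)}>s\}$. Then $Z_a=\int_0^\infty\|f_{a,s}\|^2ds$. Let $\nu_a$ be the probability measure with density $Z_a^{-1}\int|f_{a,s}|^2ds$, and let $q_a$ be the fraction of $Z_a$ carried by the bad frequencies. If $b$ extends $a$, then $f_b=\chi_{ab}f_a$, where $\chi_{ab}$ has spectrum in $G_b^*/2$ and $\int|\chi_{ab}(x)|^2db=1$. We apply \eqref{drop} to each level set of the weight and obtain
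\begin{equation}\label{Z}
Z_b\le Z_a\int|\chi_{ab}|^2d\nu_a,\qquad \int Z_b\,db\le Z_a\big(1-(1-e^{-\e\Lambda})q_a\big).
\end{equation}

Put $I_j=\mathbf E\log(P_{a_j}/Z_{a_j})$. Jensen's inequality gives $I_0\ge-\e T$. Since $P_a\le Z_a/p$, we have $I_J\le\e T$. By Jensen's inequality and \eqref{Z},
\[
I_{j+1}-I_j\ge(1-e^{-\e\Lambda})\,\mathbf Eq_{a_j},\qquad I_{j+n}-I_j\ge\mathbf E\,\mathcal H_n(a_j).
\]
Here $\mathcal H_n(a)$ is the relative entropy of the law of the next $n$ observations when $x$ has law $\mu_a$, with respect to their law when $x$ has law $\nu_a$. Take $n\to\infty$ with $n\e\to0$ and $n=o(J)$. On average over $j$, we get $\mathbf Eq_{a_j}\le C/\Lambda$ and $\mathbf E\mathcal H_n(a_j)\le Cn\e$, with $C$ independent of $\Lambda$.

By Lemma~\ref{track} and Markov's inequality we can thus choose $a$ such that $q_a\le C/\Lambda$, $\mathcal H_n(a)\to0$, and $\mu_a$ gives mass at least $c_0/2$ to the $h^\lambda r$-neighbourhood of the favourable points. From now on we use $G_a$-coordinates. By Pinsker's inequality, the two laws of the $n$-th next observation are $o(1)$ apart in total variation. This observation is $x+o(1)$ in probability. Hence $\nu_a(W+B(o(1)))\ge\mu_a(W)-o(1)$ for every set $W$.

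We now fix $\Lambda$ large. Markov's inequality in $s$ provides $g=f_{a,s}/\|f_{a,s}\|$ such that
\begin{itemize}
\item $g$ has mass $1-o(1)$ within $o(1)$ of $X'$;
\item $g$ has mass at least $c_0/6$ within $o(1)$ of the favourable points;
\item the bad frequencies carry mass at most $c_0/24$.
\end{itemize}

Fix $\phi\in C_0^\infty(B(1/40))$ of norm $1$, and put $g_{y,\xi}(z)=g(y+z)e^{-i\xi\cdot z}$. Draw $(y,\xi)$ with density $(2\pi)^{-2}|\langle g_{y,\xi},\phi\rangle|^2$, and let $u=g_{y,\xi}/\langle g_{y,\xi},\phi\rangle$. The marginals of this density are $|g|^2$ and $|\hat g|^2$, normalized and convolved with fixed densities. So, with probability at least $c_0/12$, the point $y$ is within $1/30$ of a favourable point and $\xi$ is within $O(1)$ of a good frequency in the spectrum of $g$. Moreover $\mathbf E|\langle u,\psi\rangle|^2\le\|\psi\|^2$ for all $\psi$, and hence
\[
\mathbf E\|(1+|z|^2-\Delta)^{-2}u\|^2\le C.
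\]
The same bound holds with $o(1)$ in place of $C$ for the part of $u$ which lies away from $X'$. We can therefore choose $(y,\xi)$ and pass to a limit in $\mathcal S'$. The limit $u$ satisfies $\langle u,\phi\rangle=1$. It is supported in a limit of $X'-y$, and its spectrum is at bounded distance from a set $Y_\infty$ as in Lemma~\ref{holes}.

Centre the coordinates at the favourable point, and let $\Psi$ be the limit of $\Psi_{t_j}$. The set $S=\supp u\cap B(1/10)$ is not empty. By \eqref{td}, $\Psi$ is constant on each connected subset of $S$.

In case (1), we claim that $\supp u$ has a cap. Intersect $S$ with a small closed disc about one of its points. If the component of the centre is a point, then $S$ has a nonempty compact open subset, which is a cap. Otherwise $S$ contains a nontrivial continuum in a real fibre of $\Psi$. By Lemma~\ref{tame}, this fibre is a real analytic set of dimension one with no segment. So near some point $z\in S$ it is a smooth arc of nonzero curvature. Take a small closed disc about $z$, and a closed half plane which cuts a much shorter piece around $z$ out of this arc. In their intersection with $S$, the component of $z$ does not reach the circle. It is thus contained in a compact relatively open set which does not reach the circle, and this set is a cap. Lemmas~\ref{cap} and~\ref{holes} now contradict each other.

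In case (2), $\Psi$ is nonconstant, and it depends only on $z_1$ by Proposition~\ref{flat}(2),(3). So $S$ projects into a closed nowhere dense set of values of $z_1$. Multiply $u$ by a cutoff in $z_2$ near a point of $S$. The support of the product has a nonempty compact open subset. Its spectrum is at bounded distance from $Y_\infty+\{0\}\times\R$. The two lemmas again give a contradiction. \qed

\section{Existence of a good time}\label{s4}
We fix a small $\kappa>0$, depending only on $F$ (see Lemma~\ref{angle}), and parameters
\begin{equation}\label{param}
\kappa\gg\eta\gg\delta_+\gg\delta_-\gg\delta_0\gg\sigma\gg\e .
\end{equation}
For a matrix $A$ put $\hat A=A/|\det A|^{1/2}$. For an interval of times $I$ along an orbit of $K$, let $A_I$ be the unstable derivative from its first to its last time, and let $\ell(I)=\frac1{2T}\log|\det A_I|$.

\begin{definition}
Let $L\le1/2$. The interval $I$ is \emph{$L$-admissible} if
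\begin{equation}\label{adm}
\|A_I^{-1}\|\le h^{1/2-L-\kappa},\qquad|\det A_I|\le h^{-1/2+\kappa+4\eta}.
\end{equation}
\end{definition}

This condition weakens as $L$ grows, and it forces $L\ge L_0=1/4-\kappa/2+2\eta$. For $L\ge1/2-\kappa$ it holds for an interval reduced to a point, and we then always use that interval. We shall see in Section~\ref{s5} that an admissible interval allows one to use the uncertainty principle at scale $h^L$.

\emph{Grid times} are the multiples of $\lfloor\e T\rfloor$. Let $m$ be a grid time, $L\in(1/2-\e\mathbb N)\cap[L_0,1/2]$, and $I$ an interval whose ends are grid times. We submit the orbit of $\rho$ to the following \emph{tests}, where $X$ and $Y$ are taken at $F^m\rho$.
\begin{itemize}
\item[$(+)$] $I$ ends at $m$ and is $L$-admissible, and $0\in X$ is not $\delta_+$-flat at scale $h^L$.
\item[$(-)$] $I$ starts at $m$ and is $L$-admissible, and $0\in Y$ is not $\delta_-$-flat at scale $h^L$.
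\item[$(0)$] $0\in X$ and $0\in Y$ are $\delta_-$-flat at scale $h^{1/2}$, in directions with $|v\cdot w|\ge h^{\delta_0}$.
\end{itemize}

\begin{proposition}\label{good}
Every orbit of $K$ passes one of these tests at some time $|m|\le CT$.
\end{proposition}

\subsection{Flat directions and the derivative}
Let $B_0=\mathrm{Id},B_1,\dots$ be $2\times2$ matrices of determinant $\pm1$ with $B_{j+1}B_j^{-1}$ bounded. Let $v$ be a unit vector and $a_j=|B_jv|$. Write $B_jv^\perp$ as the sum of $c_jB_jv$ and an orthogonal vector, which has length $1/a_j$. Then $|c_{j+1}-c_j|\le Ca_j^{-2}$, so
\begin{equation}\label{tri}
\|B_k\|\le C(1+k)\,a_k\max_{j\le k}a_j^{-2}.
\end{equation}

\begin{lemme}\label{contract}
If $0\in X_\rho$ is $\delta$-flat at scale $r=h^L$ in the direction $v$, there is $k\ge0$ such that $\ell([0,k])\le L+o(1)$ and $|\hat A_kv|\le h^{\delta/6}$.
\end{lemme}

Let $t=t(0,B(r))$, $\e_2\ll\e_1\ll\delta$, and $B=B(h^{2\e_2}r)$. The cell $U_t$ contains the long segment. By Proposition~\ref{power}(1),(2) and the Cauchy inequalities,
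\[
\sup_B|\partial_v\Psi_t|\le h^{\delta-2\e_2}/r,\qquad \sup_B\|d\Psi_t\|\ge h^{\e_1}/r.
\]
The maps $\Psi_s$, $s\le t$, are bounded on $r\B$. So on $B$ their derivatives are polynomials of bounded degree, up to any given power of $h$. By the Remez inequality~\cite{BG}, such a polynomial is smaller than $h^{\e_1}$ times its maximum only on a fraction $O(h^c)$ of $B$. Hence there is $z\in B$ such that
\[
\|d\Psi_t(z)\|\ge h^{-\delta/2}|\partial_v\Psi_t(z)|,\qquad|\partial_v\Psi_s(z)|\ge h^{2\e_1}|\partial_v\Psi_s(0)|\quad\text{for all }s\le t.
\]
By \eqref{tri}, $|\partial_v\Psi_s(z)|\le h^{\delta/5}|\det d\Psi_s(z)|^{1/2}$ for some $s\le t$. The determinants at $z$ and $0$ are comparable, by bounded distortion, and they are $O(r^{-2})$. We take $k=n_0s$ and use Lemma~\ref{cells}(2). \qed

\begin{lemme}\label{transport}
Let $k>0$ satisfy $b=\ell([0,k])\le1/4-\kappa/4$ and $\|\hat A_k\|\le h^{-2\sigma}$, and let $\sigma\ll\delta\ll\kappa$. Suppose that $0\in X_{F^k\rho}$ is $\delta$-flat at scale $r=h^{1/2-b}$ in the direction $v$. Then $0\in X_\rho$ is $\delta/2$-flat at scale $h^{1/2-3\sigma}$ in the direction of $A_k^{-1}v$.
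\end{lemme}

The map $\varphi=F^{-k}$ between the unstable manifolds has bounded second derivatives. Since $1/2-2b\ge\kappa/2$, the differential of $A_k\varphi$ is $\mathrm{Id}+O(h^{\kappa/4})$ on $B(h^{-\delta}r)$. Denote by $U_t'$ the cells at $F^k\rho$. By Lemma~\ref{cells}(2) we have on real points
\[
U_{t+k'+C}\subset\varphi(U_t')\subset U_{t+k'-C},\qquad k'=\lfloor k/n_0\rfloor.
\]
Take the first $t$ with $B(r)\not\subset U_t'$. By Proposition~\ref{power}(1) and \eqref{schwarz}, $U'_{t+2C}$ contains the ellipse with semi-axes $h^{\sigma-\delta}r$ along $v$ and $h^\sigma r$ across. So $U_{t+k'+C}$ contains the image under $A_k^{-1}$ of half its major axis. It does not contain $\varphi(B(r))$, which lies in $B(h^{1/2-3\sigma})$. \qed

\begin{lemme}\label{loop}
Let $I$ have grid times as ends, with $b=\ell(I)\le1/2+\sigma$ and $\|\hat A_I\|\le h^{-2\sigma}$. Then at each of its ends, $I$ has an $L$-admissible subinterval with grid ends, where
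\[
L=1/2-b\quad\text{if } b\le1/4-\kappa/4,\qquad L=b-\eta\quad\text{otherwise.}
\]
\end{lemme}

Put $b_0=1/4-\kappa/2-2\eta$. If $b\le b_0$ we take $I$ itself. Otherwise let $I'$ be the longest such subinterval with $\ell(I')\le b_0$. The rest of $I$ is uniformly expanding, so $\|A_{I'}\|\le h^{-b-2\sigma+c(b-b_0)}$. In dimension two this gives
\[
\|A_{I'}^{-1}\|=\|A_{I'}\|/|\det A_{I'}|\le h^{2b_0-b-3\sigma+c(b-b_0)}.
\]
In the first case the exponent is at least $b-\kappa$. In the second, $c(b-b_0)\ge c\kappa/4\ge6\eta$, so it is at least $1/2-b+\eta-\kappa$. \qed

\subsection{Proof of Proposition~\ref{good}}
Suppose that all tests fail for $|m|\le CT$, with $C$ large. We turn directions in the $\xi$ plane by a right angle. This rotation conjugates ${}^tA^{-1}$ to $A/\det A$. So the lemmas above apply to $Y$ with the same matrices $\hat A_k$, for $k\le0$.

Fix a grid time $m$. The origin of $X$ is $\delta_-/2$-flat at scale $h^L$ whenever an $L$-admissible interval with grid ends finishes at $m$. Indeed, round $L$ up to the grid, use the failure of $(+)$, and apply Proposition~\ref{flat}(2). The same holds for $Y$ with intervals starting at $m$. On each side the admissible exponents form an interval ending at $1/2$. By Proposition~\ref{flat}(1),(2), used a bounded number of times, and by the failure of $(0)$, all these flat directions are within $O(h^{\delta_0})$ of one direction $v(m)$.

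Let $A_{m,j}$ be the unstable derivative from time $m$ to time $j$, and $a_j=|\hat A_{m,j}v(m)|$. Let $k_-(m)<m<k_+(m)$ be the nearest grid times where $a_j\le h^\sigma$, and put $b_+=\ell([m,k_+])$, $b_-=\ell([k_-,m])$. On $[k_-,k_+]$ we have $a_j\ge h^{\sigma+C\e}$. By \eqref{tri}, as long as $|j-m|=O(T)$,
\begin{equation}\label{stable}
a_j/2\le|\hat A_{m,j}v'|\le2a_j\qquad\text{if } j\in[k_-,k_+],\quad|v'-v(m)|\le h^{\delta_0/2}.
\end{equation}
So Lemma~\ref{contract} shows that $k_\pm$ exist, and that
\begin{equation}\label{b}
b_\pm\le L+\sigma\qquad\text{for every $L$ which is admissible for the tests $(\pm)$ at $m$.}
\end{equation}
In particular $b_\pm\le1/2+\sigma$. By \eqref{tri}, $\|\hat A_{m,k_\pm}\|\le h^{-2\sigma}$.

Suppose for instance that $b_+\le b_-$; the other case is symmetric. Then $b_+\le1/4-\kappa/4$. Otherwise Lemma~\ref{loop} would provide a $(b_+-\eta)$-admissible interval starting at $m$, and \eqref{b} would give $b_-<b_+$.

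Put $m'=k_+(m)$. By Lemma~\ref{loop}, a $(1/2-b_+)$-admissible interval ends at $m'$. So the origin of $X$ at time $m'$ is flat at scale $h^{1/2-b_+}$, in a direction close to $v(m')$. By Lemma~\ref{transport} and Proposition~\ref{flat}, the direction $v'$ of $A_{m,m'}^{-1}v(m')$ is within $h^{\delta_0/2}$ of $v(m)$. Therefore \eqref{stable} gives
\[
|\hat A_{m',j}v(m')|=\frac{|\hat A_{m,j}v'|}{|\hat A_{m,m'}v'|}\ge\frac{h^{C\e}}4>h^\sigma,\qquad k_-(m)\le j\le m'.
\]
Hence $k_-(m')<k_-(m)$. Also $k_+(m')\ge k_+(m)+c\sigma T$, because a contraction by $h^\sigma$ takes at least $c\sigma T$ steps.

Thus the interval $[k_-,k_+]$ of $m'$ contains that of $m$ and is longer by $c\sigma T$. We start from $m=0$ and repeat this $O(1/\sigma)$ times. This contradicts $b_\pm\le1/2+\sigma$. \qed

\section{Proof of Theorem~\ref{th3}}\label{s5}
We now specify the parameters in \eqref{param}. We take $\delta_+$ suitable for Proposition~\ref{FUP}(1) with $\lambda=\lambda_+=\eta/20$. We take $\delta_-$ suitable for the same statement for $F^{-1}$, with $\lambda=\lambda_-=\delta_+/10$. We take $\lambda_0\ll\delta_-$ suitable for Proposition~\ref{FUP}(2) with $\delta=\delta_-$, and put $\delta_0=\lambda_0/10$. The number of tests in Proposition~\ref{good} is bounded. We use the Weyl calculus of the classes $S_\delta$, $\delta<1/2$, in fixed charts near the pieces of $K$, see~\cite{Zb}.

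\subsection{Admissible intervals}
Let $L<1/2-\kappa$ and $a=1/2-L-\kappa$, so that $0<a\le L-4\eta$. Fix a smooth function $\psi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define a function on the orbits of $K$ by
\[
\phi_I=\psi\big(h^{-a}\|A_I^{-1}\|\big)\,\psi\big(h^{1/2-\kappa-4\eta}|\det A_I|\big).
\]
For $L\ge1/2-\kappa$ we put $\phi_I=1$.

\begin{lemme}\label{angle}
Consider an orbit with $\phi_I>0$, and let $\rho$ be its point at the last time of $I$. Let $\mathcal N$ be the set of points within $Ch^{L-\eta}$ of $\rho$ and within $Ch^{1/2-\kappa-\eta}$ of $W^u(\rho)$.
\begin{enumerate}
\item The function $\phi_I$ changes by $O(h^\e)$ if we replace the orbit by one which meets $\mathcal N$ at the last time of $I$, or by one which is $h^{1/2-\kappa}$-close to it at some time of $I$.
\item If $z,z'\in\mathcal N$ lie on local unstable manifolds, the angle between the tangent planes at these points is at most
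\begin{equation}\label{slope}
h^{2\eta-L}\big(|z-z'|+h^{1-L}\big).
\end{equation}
\end{enumerate}
If $L\ge1/2-\kappa$, the bound \eqref{slope} holds for all nearby $z,z'$.
\end{lemme}

Consider any orbit of $F$ which stays within $e\le h^a$ of the given one during $I$. By the graph transform, its derivatives are conjugate, through matrices $\mathrm{Id}+O(e)$, to block diagonal ones. The blocks are within $O(e)$ of those of the given orbit. Products of the contracting blocks, and of the inverses of the expanding ones, therefore change by $O(e)$. Their determinants change by a factor $1+O(Te)$. Over the whole of $I$ these products have norm $O(h^a)$. Since $\|A\|=\|A^{-1}\|\,|\det A|$ in dimension two, the derivative between any two times of $I$ is $O(h^{4\eta-L})$.

By a continuity argument, all the orbits in (1), and those of all points of $\mathcal N$, stay within $e=Ch^{a+3\eta}$ of the given one. This proves (1), since the change of the metric on $E^u$ only contributes a factor $1+O(e^\vartheta)$.

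For (2), go back to the first $k$ such that $\|A_{-k}\|\le2h^a$. Over these $k$ steps the derivatives are bounded by $N=C\min(h^{4\eta-L},h^{-C_2a})$, where $C_2$ depends only on $F$. Put $d=|z-z'|$. The two backward orbits stay within $Nd$ of each other. At time $-k$ the planes differ by $O((Nd)^\vartheta)$, and the graph transform multiplies this difference by $O(h^{2a})$. So the angle is at most
\[
CNd+Ch^{2a}(Nd)^\vartheta\le Ch^{4\eta-L}d+Ch^{-L-2\kappa}(Nh^{1-L})^\vartheta(d+h^{1-L}).
\]
Now $Nh^{1-L}\le C\min(h^{2a},h^{1/2-C_2a})\le Ch^{1/(C_2+2)}$. We obtain \eqref{slope} if $3\kappa\le\vartheta/(C_2+2)$, which is our condition on $\kappa$. For $L\ge1/2-\kappa$, the H\"older bound $Cd^\vartheta$ suffices. \qed

\subsection{Localization near the invariant manifolds}
A \emph{box} of size $(r_u,r_s)$ at $\rho\in K$ is the set of points $\rho+z^u+z^s$ with $z^u\in E^u(\rho)$, $z^s\in E^s(\rho)$, $|z^u|\le r_u$, $|z^s|\le r_s$. We always assume $r_u,r_s\ge h^{1/2-2\e}$. If $r_s<r_u$, we require that $r_u^2\le r_s$ and that, in any fixed dilate of the box, the local unstable manifolds make an angle $O(r_s/r_u)$ with $E^u(\rho)$. We make the symmetric requirement if $r_u<r_s$. Boxes of the same size which meet are then comparable, so they carry partitions of unity. A symbol has \emph{type} $(r_u,r_s)$ if it is a sum of uniformly smooth bump functions of such boxes, with bounded overlap.

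A state $u$ is \emph{$\varrho$-localized} on a Lagrangian surface $W$ if
\[
\Op(p_1)\cdots\Op(p_k)u=O(h^{-N}\varrho^k)
\]
for all smooth symbols $p_i$ vanishing on $W$, with $N$ independent of $k$.

Consider a product of $O(T)$ factors $M$. Insert a bounded number of operators $\Op(b)$, $b\in S_{1/2-2\e}$, at least $C_3T$ steps away from both ends. Expand the product according to the pieces of $K$ which are visited. Up to $O(h^\infty)$ we get $O(h^{-C})$ terms, each attached to an orbit $(\rho_j)$ of $K$. By expansivity, each term is microlocalized in a small neighbourhood of $\rho_j$ at time $j$, except for a bounded number of times at the ends.

\begin{lemme}\label{loc}
Suppose that the symbols inserted up to time $m$ have types with $h/r_u\le\varrho\le h^{1/2}$. Then in each term, the state at time $m$ coming from a unit vector is $\varrho$-localized on $W^u(\rho_m)$. With $\varrho=h^{1/2}$, no assumption on the types is needed. The same holds for the adjoint product, with $r_s$ and $W^s$.
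\end{lemme}

We quantize the coordinates at the points $\rho_j$ by microlocally unitary operators. Near $\rho_j$ we have $\xi\circ F=c(x,\xi)\xi$, with $\|c\|<\theta_1<1$. Let $N_k(j)$ be the norm of the tensor $(hD)^{\otimes k}$ applied to the state at time $j$. Egorov's theorem and $\|M\|\le1$ give
\[
N_k(j+1)\le\theta_1^kN_k(j)+C_k\sum_{i=1}^kh^iN_{k-i}(j)+O(h^\infty).
\]
So $N_k=O(h^k)$ after $C_3T$ steps, and the factors $M$ preserve the bounds $N_k=O(\varrho^k)$.

It remains to treat $\Op(b)$. The boxes whose double misses $W=W^u(\rho_j)$ contribute $O(h^\infty)$. Let $p$ vanish on $W$, so that $H_p$ is tangent to $W$. On the other boxes, the component of $H_p$ along $E^s$ is $O(r_s/r_u)$, together with its derivatives at the scale of the box. The higher terms of the Weyl commutator are $O(h^{3/2})$. Hence each commutation with $\Op(p)$ produces $h/r_u$ times a symbol of the same kind. This proves the lemma; for a general $b\in S_{1/2-2\e}$, each commutation gains $h^{1/2}$. \qed

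\medskip
Since $W^u$ and $W^s$ are transversal, we deduce that
\begin{equation}\label{point}
\text{a term is $O(h^\infty)$ if a symbol inserted at time $j$ vanishes within $h^{1/2-\e}$ of $\rho_j$.}
\end{equation}

\subsection{Splitting the product}
Call $\phi:K\to[0,1]$ \emph{slow} if it varies by $O(h^\e)$ over distances $h^{1/2-3\e}$. A symbol $b\in S_{1/2-2\e}$ \emph{represents} $\phi$ if $b(z)=\phi(\rho)+O(h^\e)$ whenever $\rho\in K$ and $|z-\rho|\le Ch^{1/2-\e}$. A partition of unity provides such a symbol, equal to $1$ within $h^{1/2-\e}$ of $\{\phi=1\}$.

By \eqref{point}, the $L^2$ bound for symbols and Egorov's theorem, each of the following operations changes our product by $O(h^\e)$:
\begin{itemize}
\item replacing a representative by another one;
\item factoring or reordering the cutoffs inserted at one time;
\item replacing $\phi$ at time $j+1$ by $\phi\circ F$ at time $j$, if both are slow.
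\end{itemize}
By Lemma~\ref{angle}(1), $\phi_I$ is slow at every time of $I$. So it can be moved to either end of $I$, at a cost $O(Th^\e)$. By both parts of that lemma, at the last time of $I$ it has a representative of type
\begin{equation}\label{wtype}
(h^{L-\eta},h^{1/2-\kappa-\eta}),
\end{equation}
with boxes centred where $\phi_I>0$. At the first time of $I$, the two sizes are exchanged.

For each test, let $b$ be a symbol with values in $[0,1]$, built from boxes centred at the points of $K$ which satisfy the flatness condition of the test. We take $b=1$ on the half boxes at all these points. Its type is
\[
(h^{L-\delta_+},h^{L-\eta})\ \text{ for }(+),\qquad(h^{L-\eta},h^{L-\delta_-})\ \text{ for }(-),\qquad(h^{1/2-10\lambda_0},h^{1/2-10\lambda_0})\ \text{ for }(0).
\]
These sizes are allowed, by H\"older continuity. The function of the test is $\phi=b\,\phi_I$, or $\phi=b$ for $(0)$, taken at time $m$. It equals $1$ on the orbits which pass the test.

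We order the tests by increasing values of $L$ for $(+)$ and of $L+\eta/2$ for $(-)$, and we put the tests $(0)$ last. Write
\[
1=\sum_i\phi_i\prod_{i'<i}(1-\phi_{i'})+\prod_i(1-\phi_i).
\]
Take $n=\lceil C_0T\rceil$ with $C_0$ large, and place time $0$ in the middle of $M^n$. Inserting representatives at the times of the tests gives the corresponding exact decomposition of $M^n$. The last term is $O(h^\infty)$, by Proposition~\ref{good} and \eqref{point}. We expand each of the other terms into monomials in the functions $b$ and $\phi_I$. It remains to bound each monomial by a positive power of $h$.

Suppose that test $i$ is of kind $(+)$, with parameters $m,L,I$. We move every factor $\phi_{I'}$ to the last time of $I'$. Because of the ordering, all the symbols in the monomial then have types satisfying
\begin{equation}\label{types}
r_u\ge h^L,\qquad r_s\ge h^{1/2-10\lambda},
\end{equation}
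with $\lambda=\lambda_+$. For a test $(0)$ the same holds with $L=1/2$ and $\lambda=\lambda_0$. For a test $(-)$ we move every $\phi_{I'}$ to the first time of $I'$. We then get \eqref{types} with $r_u,r_s$ exchanged and $\lambda=\lambda_-$. By passing to adjoints, it suffices to treat $(+)$ and $(0)$.

\subsection{End of the proof}
Write the symbol $b$ of test $i$ as a sum of bump functions $\chi_k$. Let $\tilde\chi_k$ be bump functions of slightly larger boxes, equal to $1$ near $\supp\chi_k$. Up to $O(h^\infty)$, a matrix element of the monomial between unit vectors is $\sum_k\langle g_k,f_k\rangle$. Here $g_k$ is the state at time $m$, with all the cutoffs of that time applied and $\Op(\chi_k)$ last, and $f_k$ is $\Op(\tilde\chi_k)$ applied to the adjoint state. By bounded overlap, $\sum\|g_k\|^2+\sum\|f_k\|^2\le C$. So it suffices to prove, dropping $k$, that
\begin{equation}\label{goal}
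|\langle g,f\rangle|\le Ch^\beta\|g\|\|f\|+O(h^\infty).
\end{equation}

We use the coordinates at the centre of the box, where Proposition~\ref{FUP} applies with $r=h^L$. Both states are $O(h^\infty)$ outside the disc $B=B(Ch^{L-\delta})$, where $\delta=\delta_+$ for $(+)$ and $\delta=10\lambda_0$ for $(0)$.

By Lemma~\ref{loc} and \eqref{types}, $f$ is a sum of $O(h^{-C})$ states which are $h^{L+10\lambda}$-localized on stable manifolds. In the box such a manifold is given by $x=x_0+O(h^{(L-\eta)(1+\vartheta)})$, with $x_0\in X'$. Hence $f=\zeta f+O(h^\infty)$, where $\zeta(x)$ is a cutoff supported in $X'+B(h^{L+\lambda})$, with $\partial^\alpha\zeta=O(h^{-(L+\lambda)|\alpha|})$. We must estimate $\zeta g$.

Likewise $g=\sum g_w+O(h^\infty)$, with $O(h^{-C})$ terms. Each $g_w$ is $h^{1-L}$-localized on an unstable manifold $\xi=\nabla\varphi_w(x)$, and $\xi_w=\nabla\varphi_w(0)$ belongs to $Y'$. If $L<1/2-\kappa$, the cutoff \eqref{wtype} has been applied at time $m$. So we may keep only the manifolds which meet a set $\mathcal N$ of Lemma~\ref{angle} above $B$. By \eqref{slope} and Gronwall's lemma they stay in such a set above all of $B$. In the same way, in all cases, if $|\nabla(\varphi_w-\varphi_{w'})|=d\le h^{1/2-\kappa}$ at one point of $B$, then
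\begin{equation}\label{parallel}
\nabla(\varphi_w-\varphi_{w'})\ \text{ varies by at most }\ h^\eta(d+h^{1-L})\ \text{ on }B.
\end{equation}
By interpolation, the $k$-th derivatives of this gradient are $O(h^{-Lk})$ times the same bound.

Say that $u$ has \emph{class $w$} if it is negligible outside a fixed dilate of $B$ and if, for every $\e'>0$, the function $e^{-i\varphi_w/h}u$ has spectrum in $B(h^{-L-\e'})$ up to $O(h^\infty)$. This is the case for $g_w$. Put $\varrho=h^{1-L-2\lambda}$, and select a maximal $\varrho$-separated family $(\xi_i)$ among the $\xi_w$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $B(2)$ and supported in $B(3)$. Put
\[
e_i=e^{i(\varphi_i-\xi_i\cdot x)/h},\qquad\Pi_i=e_i\,\chi\big((hD-\xi_i)/\varrho\big)\,e_i^{-1}.
\]
Let $u$ have class $w$. If $|\xi_w-\xi_i|\le10\varrho$, then \eqref{parallel} shows that $e_i^{-1}u$ has spectrum in $\xi_w/h+B(h^{-L-\e'})$, up to $O(h^\infty)$. So $\Pi_iu$ has class $w$, and it equals $u+O(h^\infty)$ if $|\xi_w-\xi_i|\le\varrho$. If $|\xi_w-\xi_i|>10\varrho$, then either \eqref{parallel} applies, or the gradients differ by at least $h^{1/2-\kappa}$ on all of $B$. In both cases $\Pi_iu=O(h^\infty)$ by nonstationary phase. In particular only a bounded number of the $\Pi_i$ act on a given class.

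Define $u_i=\Pi_i(1-\Pi_{i-1})\cdots(1-\Pi_1)g$. By the above, and since $0\le\Pi_i\le1$,
\[
g=\sum u_i+O(h^\infty),\qquad\sum\|u_i\|^2\le\|g\|^2 .
\]
Up to $O(h^\infty)$, the function $e_i^{-1}u_i$ has spectrum in $h^{-1}Y'+B(h^{-L-\e'})$. So Proposition~\ref{FUP} gives $\|\zeta u_i\|\le h^\beta\|u_i\|+O(h^\infty)$. By the same nonstationary phase argument, $\zeta u_i$ and $\zeta u_{i'}$ are orthogonal up to $O(h^\infty)$ when $|\xi_i-\xi_{i'}|\ge100\varrho$. Hence $\|\zeta g\|\le Ch^\beta\|g\|+O(h^\infty)$. This proves \eqref{goal}, and Theorem~\ref{th3} follows after decreasing $\beta$. \qed

\section{Spectral gap and smoothing effect}\label{s6}
\subsection{Reduction to the boundary}
The reduction of the obstacle problem to a quantized billiard map is due to Nonnenmacher--Sj\"ostrand--Zworski~\cite[Section 6]{NSZ}; see also~\cite{Va2}. We need only a polynomial bound, for which a short version suffices.

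Let $F$ be the billiard map on the coball bundle of $\Sigma=\partial\Omega$, and let $K$ be the set of points whose trajectory is bounded in both directions. Under the assumptions of Theorem~\ref{th1}, $K$ is compact, contains no glancing point, and is hyperbolic. It is homeomorphic to the set of sequences $(w_j)_{j\in\mathbb Z}$ in $\{1,\dots,N\}$ with $w_j\ne w_{j+1}$, see \cite{Ik,NSZ,PS2}. So Theorem~\ref{th3} applies.

Let $\alpha$ be small. Suppose that $R_\chi$ is not polynomially bounded at high frequency in $|\im\tau|\le\alpha$; this includes the case where it has infinitely many poles there. Then there are sequences $h\to0$, $\tau\in h^{-1}+i[-\alpha,\alpha]$, and outgoing solutions of
\[
(-\Delta_D-\tau^2)u=\chi f,\qquad\|f\|=O(h^\infty),\qquad\|u\|_{L^2(\Omega\cap\{|x|<R\})}=1,
\]
with $R$ large and fixed. Far from the obstacles, $u$ is given by the free outgoing resolvent, so its semiclassical wave front set has no incoming point. By the Melrose--Sj\"ostrand theorem~\cite{MS}, this wave front set is a union of generalized rays. It is closed and not empty, and its rays are bounded in the past. It therefore contains a trapped ray.

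Near $K$ all reflections are transversal. Let $v$ be the Neumann trace of $u$, multiplied near $K$ by a quantization of $(1-|\xi|^2)^{-1/4}$. This normalization makes $|v|^2$ proportional to the energy flux. The parametrix of geometric optics shows that the wave front set of $v$ near $K$ is the trace of that of $u$. It also shows that $v=M_0v$ microlocally near $K$, where $M_0$ is a Fourier integral operator associated with $F$. The principal symbol of $M_0$ has modulus $e^{-l\im\tau}$, where $l$ is the length of the free flight.

A point close to $K$ whose trajectory is bounded in the past stays close to $K$ in the past; otherwise a limit of exit points would be a trapped point outside $K$. So near $K$ the wave front set of $v$ lies in the union $\Gamma$ of the local unstable manifolds. On $\Gamma$ the function $q=\sum_{j\ge0}\dist(F^{-j}\cdot,K)$ is continuous. For small $c$ we have $F^{-1}\{q\le c\}\subset\{q\le c'\}$ with $c'<c$. Choose a cutoff $0\le a\le1$, supported near $K$, equal to $1$ near $\{q\le c'\}$, with $\supp a\cap\Gamma\subset\{q\le c\}$. Then $w=\Op(a)v$ and $M=\Op(a)M_0$ satisfy
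\[
w=Mw+O(h^\infty),\qquad\|M\|\le e^{C\alpha}.
\]
Apply Theorem~\ref{th3} to $e^{-C\alpha}M$, with $n=\lceil C_0T\rceil$. We get $\|M^n\|\le C'h^{\beta-CC_0\alpha}\le1/2$ if $\alpha$ is small. Hence $w=O(h^\infty)$. This is impossible, because the wave front set of $v$ meets $K$.

In dimension three $R_\chi$ is meromorphic on $\C$ and has no real pole~\cite[Chapter 4]{DZ}. After decreasing $\alpha$, we obtain the holomorphic extension and \eqref{poly}.

\subsection{Proof of Theorems~\ref{th1} and~\ref{th2}}
The semiclassical maximum principle of \cite[Lemma 4.7]{Bu} concerns functions holomorphic near $[1/2,3/2]+i[-\alpha'h,\alpha'h]$, where $\alpha'>0$ is fixed. If such a function is $O(h^{-p})$ there, and $O(1/|\im z|)$ in the half corresponding to the physical sheet, then it is $O(h^{-1}\log(1/h))$ on $[4/5,6/5]$. We apply it to the matrix elements of $h^{-2}R_\chi(z/h)$ and obtain \eqref{log}. This completes the proof of Theorem~\ref{th1}.

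In \cite[Section 4]{Bu}, the estimate of Theorem~\ref{th2} is derived from the resolvent bound \eqref{log} by a Fourier transform in time and a $TT^*$ argument, with no other use of the geometry. Theorem~\ref{th2} follows. \qed

\medskip
We end with the statement for which Ikawa introduced his two hypotheses.

\begin{theoreme}[Exponential decay of the local energy]
Let $\Omega$ be as in Theorem~\ref{th1}, $R>0$ and $0<s<1/2$. There are $C,c>0$ such that every solution of the Dirichlet wave equation in $\Omega$, with data $(u_0,u_1)\in(H^{1+s}\cap H_0^1)\times H^s$ supported in $\{|x|\le R\}$, satisfies
\[
\int_{\Omega\cap\{|x|<R\}}\big(|\nabla u|^2+|\partial_tu|^2\big)\,dx\le Ce^{-ct}\big(\|u_0\|_{H^{1+s}}^2+\|u_1\|_{H^s}^2\big),\qquad t\ge0.
\]
\end{theoreme}

For data in the domain of a high power of $\Delta_D$, the bound \eqref{poly} allows us to move the contour of the inverse Laplace transform to $\im\tau=-\alpha/2$, as in~\cite{Ik}. This gives exponential decay with a finite loss of derivatives. Interpolation with the conservation of energy reduces the loss to $s$. \qed

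\begin{thebibliography}{99}
\bibitem{BBR} J.-F. Bony, N. Burq, T. Ramond, \emph{Minoration de la r\'esolvante dans le cas captif}, C. R. Math. Acad. Sci. Paris 348 (2010).
\bibitem{BD} J. Bourgain, S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018).
\bibitem{BG} Yu. Brudnyi, M. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973).
\bibitem{Bu} N. Burq, \emph{Smoothing effect for Schr\"odinger boundary value problems}, Duke Math. J. 123 (2004).
\bibitem{BGT} N. Burq, P. G\'erard, N. Tzvetkov, \emph{On nonlinear Schr\"odinger equations in exterior domains}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004).
\bibitem{Co} A. Cohen, \emph{Fractal uncertainty in higher dimensions}, Ann. of Math. 202 (2025).
\bibitem{Cu} T. Cunningham, \emph{Microlocal analysis and spectral gap for complex hyperbolic manifolds}, arXiv:2609.28853.
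\bibitem{DJN} S. Dyatlov, L. Jin, S. Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. 35 (2022).
\bibitem{DZa} S. Dyatlov, J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. 26 (2016).
\bibitem{DZ} S. Dyatlov, M. Zworski, \emph{Mathematical theory of scattering resonances}, Amer. Math. Soc., 2019.
\bibitem{GR} P. Gaspard, S. Rice, \emph{Semiclassical quantization of the scattering from a classically chaotic repellor}, J. Chem. Phys. 90 (1989).
\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I, II}, Springer, 1983.
\bibitem{Ik} M. Ikawa, \emph{Decay of solutions of the wave equation in the exterior of several convex bodies}, Ann. Inst. Fourier 38 (1988).
\bibitem{JZZ} L. Jin, A. Zhang, H. Zhang, \emph{Anisotropic 2D FUP and quantum open baker's map}, arXiv:2606.23160.
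\bibitem{KH} A. Katok, B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge Univ. Press, 1995.
\bibitem{Ko} P. Koosis, \emph{The logarithmic integral I}, Cambridge Univ. Press, 1988.
\bibitem{MS} R. Melrose, J. Sj\"ostrand, \emph{Singularities of boundary value problems I, II}, Comm. Pure Appl. Math. 31 (1978) and 35 (1982).
\bibitem{NSZ} S. Nonnenmacher, J. Sj\"ostrand, M. Zworski, \emph{Fractal Weyl law for open quantum chaotic maps}, Ann. of Math. 179 (2014).
\bibitem{NZ} S. Nonnenmacher, M. Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math. 203 (2009).
\bibitem{PS} V. Petkov, L. Stoyanov, \emph{Analytic continuation of the resolvent of the Laplacian and the dynamical zeta function}, Anal. PDE 3 (2010).
\bibitem{PS2} V. Petkov, L. Stoyanov, \emph{Geometry of the generalized geodesic flow and inverse spectral problems}, 2nd ed., Wiley, 2017.
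\bibitem{St} S. Sternberg, \emph{Local contractions and a theorem of Poincar\'e}, Amer. J. Math. 79 (1957).
\bibitem{Ta} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).
\bibitem{Va1} L. Vacossin, \emph{Spectral gap for obstacle scattering in dimension 2}, Anal. PDE 17 (2024).
\bibitem{Va2} L. Vacossin, \emph{Resolvent estimates in strips for obstacle scattering in 2D and local energy decay for the wave equation}, Pure Appl. Anal. 5 (2023).
\bibitem{Za} L. Zalcman, \emph{A heuristic principle in complex function theory}, Amer. Math. Monthly 82 (1975).
\bibitem{Zb} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.
\bibitem{Zw} M. Zworski, \emph{Mathematical study of scattering resonances}, Bull. Math. Sci. 7 (2017).
\end{thebibliography}
\end{document}
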